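\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,algorithm,algorithmic}
\usepackage[round]{natbib}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}
\renewcommand{\thelemma}{S\arabic{lemma}}
\newtheorem{assumption}{H\hspace{-3pt}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\FI}{\mathrm{FI}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\rZ}{\mathrm{Z}}
\newcommand{\ball}{\mathsf{B}}
\newcommand{\Move}{\textsc{Move}}
\newcommand{\Est}{\textsc{Est}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}

\title{Sampling from Symmetric Polytopes\\ in Matrix Multiplication Time}
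\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Optimisation over a polytope and uniform sampling from it are two basic tasks of high-dimensional computation. With $m$ constraints, the first is known to take $m^{\omega+o(1)}$ operations, where $\omega$ is the exponent of matrix multiplication. For the second, the best bound is about $m^{\omega+1}$ when the dimension is proportional to $m$. In this paper, we close this gap for centrally symmetric polytopes. We give a sampler which costs $m^{\omega+o(1)}$ operations and needs no warm start, no prior rounding and no bound on the aspect ratio. Each further sample costs $m^{2+o(1)}$ operations. The method is a Gibbs sampler with a Gaussian auxiliary variable, whose noise covariance is learned in polylogarithmically many rounds.
\end{abstract}

\section{Introduction}

Uniform sampling from a convex body underlies volume computation, constrained Bayesian inference and several mechanisms of differential privacy. Polytopes form the most studied explicit class, and samplers for them have long borrowed their geometry from linear programming \citep{KN12,LV18}. The costs of the two problems have nevertheless stayed far apart. A linear program with $m$ constraints can be solved in time $m^{\omega+o(1)}$, up to a logarithmic factor in the precision \citep{CLS21,JKZ26}. The fastest known sampler in dimension $n=\Theta(m)$ costs $\tilde O(m^{\omega+1})$ operations \citep{GSTY26}. Whether sampling can be done in matrix multiplication time is open.

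\medskip\noindent
We consider this question for the uniform distribution $\pi$ on a centrally symmetric polytope
\begin{equation}\label{eq:P}
\mathsf P=\{x\in\R^n:\ |\langle a_i,x\rangle|\le1\ \text{ for } i\in[m]\}.
\end{equation}
Equivalently, $\mathsf P$ is a central section of the $m$-dimensional cube. Examples include the Lipschitz functions on a graph with $m$ edges and the circulations in an undirected network with capacities. To our knowledge, no better bound was known for this class than for general polytopes.

\medskip\noindent
Two obstacles stand in the way. First, fast Markov chains need the covariance of the target, and an empirical covariance needs at least $n$ samples. At $m^2$ operations per sample, this already costs $m^2n$. Second, most mixing bounds require a warm start, and standard annealing schemes produce one in a polynomial number of stages. We remove both obstacles.

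\medskip\noindent
Our contributions are the following.
(1) Section~\ref{sec:algo} presents an adaptive proximal sampler and the main result: $\pi$ can be sampled from scratch in $m^{\omega+o(1)}$ operations.
(2) Section~\ref{sec:analysis} analyses its components. The central ones are an estimator which recovers the covariance of a truncated Gaussian from $O(\log^2m)$ samples, and a potential argument showing that polylogarithmically many such estimates suffice to learn a metric for $\pi$.
(3) Section~\ref{sec:related} compares the result with existing samplers and credits the techniques we build on.
The question for non-symmetric polytopes is not settled here. The proofs of the four propositions are given in the Appendix.

\paragraph{Notations and conventions.}
We write $[m]=\{1,\dots,m\}$, $|\cdot|$ for the Euclidean norm, $\ball$ for the unit ball, and $\|\cdot\|$, $\|\cdot\|_\HS$ for the operator and Hilbert--Schmidt norms. The standard Gaussian distribution is $\gamma$. We denote by $\KL$, $\FI$ and $W_2$ the relative entropy, the relative Fisher information and the Wasserstein distance of order 2. The letters $c,C$ stand for positive universal constants. Repeating constraints if necessary, we assume that $m$ is large, and set
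\[
\ell=\log m,\qquad \beta=\exp\big(\sqrt{\ell\log\ell}\big).
\]
Thus $\beta=m^{o(1)}$ and $\beta$ exceeds any fixed power of $\ell$. Costs are counted in the real RAM model: arithmetic operations, comparisons, elementary functions and scalar uniform or Gaussian draws have unit cost.

\section{An adaptive proximal sampler}\label{sec:algo}

Let $\bA\in\R^{m\times n}$ have rows $a_i^\top$. Our only assumption is that $\mathsf P$ is bounded.

\begin{assumption}\label{H1}
The matrix $\bA$ has rank $n$.
\end{assumption}

Given a positive definite matrix $M$, called the metric, we augment $X\sim\pi$ with $Y\sim\mathrm N(X,M)$. The conditional distribution of $X$ given $Y=y$ is the truncated Gaussian
\[
\pi_{M,y}(x)\propto\exp\{-(x-y)^\top M^{-1}(x-y)/2\}\,\mathbf 1_{\mathsf P}(x).
\]
The associated Gibbs sampler is the proximal sampler of \citet{LST21}. We always start it at the origin:
\begin{equation}\label{eq:chain}
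X_0=0,\qquad Y_j\sim\mathrm N(X_j,M),\qquad X_{j+1}\sim\pi_{M,Y_j}.
\end{equation}
The metric must be large for \eqref{eq:chain} to mix, and small for its backward step to be cheap. We look for $M$ such that
\begin{equation}\label{eq:goal}
\Cov(\pi)\preceq M\qquad\text{and}\qquad\max_{i\in[m]}a_i^\top Ma_i\le\beta^3.
\end{equation}
The matrix $M_0=(\bA^\top\bA)^{-1}$ satisfies the second condition, but it may violate the first by a factor of order $m$. Algorithm~\ref{alg:learn} enlarges it by adding multiples of conditional covariances. Each of these satisfies $a_i^\top\Cov(\pi_{M,y})a_i\le1$, which preserves the second condition.

\begin{algorithm}[h]
\caption{Learning the metric}\label{alg:learn}
\begin{algorithmic}
\STATE {\bfseries Input:} the matrix $\bA$. Set $M=M_0$ and $N=\lceil\ell^5\rceil$.
\FOR{$\lceil\ell^3\rceil$ rounds}
\STATE Run \eqref{eq:chain} from the origin and set $Y=Y_N$. \COMMENT{See Proposition~\ref{prop:billiard}}
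\STATE Compute $\hat S$ with $\Cov(\pi_{M,Y})\preceq\hat S\preceq\beta\Cov(\pi_{M,Y})$. \COMMENT{See Proposition~\ref{prop:cov}}
\STATE $M\leftarrow M+\beta\hat S$.
\STATE If $\hat S\not\succ0$ or $\max_ia_i^\top Ma_i>\beta^3$, stop and output $M_0$.
\ENDFOR
\STATE {\bfseries Output:} $M$.
\end{algorithmic}
\end{algorithm}

Running \eqref{eq:chain} once more with the learned metric gives our main result.

\begin{theorem}\label{thm:main}
Assume \textbf{H}\ref{H1} and let $\varepsilon\in(0,1/2)$. There is a randomised algorithm whose output is within total variation distance $\varepsilon$ of $\pi$ and whose expected number of operations is at most
\[
m^{\omega+o(1)}\log(1/\varepsilon)+m^{2+o(1)}\log^{C}(1/\varepsilon).
\]
Only the second term is paid again for each further sample, and $s$ samples are jointly within distance $s\varepsilon$ of $\pi^{\otimes s}$. In addition, with $m^{\omega+o(1)}$ expected operations one can compute a matrix $\hat\Sigma$ such that $\Cov(\pi)\preceq\hat\Sigma\preceq\beta\Cov(\pi)$ with probability $1-o(1)$.
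\end{theorem}

The bound does not depend on the entries of $\bA$. With $\omega\le9/4$ \citep{OpenAI26}, it reads $m^{9/4+o(1)}$. Improving it would require a faster solver for dense linear systems. Indeed, let $B$ be invertible and let $(x,t)$ be uniform on the symmetric polytope $\{|t|\le1,\ \|Bx-tb\|_\infty\le\eta\}$. Then $t$ is uniform on $[-1,1]$, so $\|B(x/t)-b\|_\infty\le2\eta$ with probability at least $1/2$, however small $\eta$ is.

\section{Detailed analysis}\label{sec:analysis}

It is convenient to change coordinates so that $M=I$, and we then write $\pi_y$ for $\pi_{I,y}$. All our metrics satisfy $M\succeq M_0$, and $x^\top M_0^{-1}x=|\bA x|^2\le m$ on $\mathsf P$. Therefore, with $r=\min(1,\min_i(a_i^\top Ma_i)^{-1/2})$,
\begin{equation}\label{eq:balls}
r\ball\subset\mathsf P\subset\sqrt m\,\ball.
\end{equation}

\subsection{Non-Asymptotic Analysis}

\subsubsection{Cost of the Backward Step}

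We sample $\pi_y$ with a billiard whose walls redraw the normal speed at each collision.

\begin{proposition}\label{prop:billiard}
Assume \eqref{eq:balls} and that the Gram matrix of the $a_i$ is available. For $y\in\R^n$, let $\mathcal H=n\log(\sqrt m/r)+m+|y|^2$. Then $\pi_y$ can be sampled within total variation distance $\varepsilon$ using $O(m\mathcal Hr^{-1}\log(\mathcal H/\varepsilon))$ expected operations.
\end{proposition}

When $r^{-1}=m^{o(1)}$ and $|y|^2=O(m)$, a backward step thus costs $m^{2+o(1)}$.

\subsubsection{Covariance Estimation from Few Samples}

The next result does not use symmetry.

\begin{proposition}\label{prop:cov}
Let $\mu\propto e^{-f}\mathbf 1_{\mathsf K}$, where $f$ is a convex polynomial of degree at most two and $\mathsf K\subset\R^n$ is a polytope given by at most $2m$ inequalities, with $n\le m$. Let $\Sigma=\Cov(\mu)$, and suppose that a matrix $D_0$ with $D_0\preceq\Sigma\preceq m^{C}D_0$ is known. From $O(\ell^2)$ independent samples of $\mu$ and with $m^{\omega+o(1)}$ operations, one can compute $\hat\Sigma$ such that $\Sigma\preceq\hat\Sigma\preceq\beta\Sigma$ with probability at least $1-\beta^{-1/5}$.
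\end{proposition}

The estimator nests Gibbs samplers with decreasing noise variances $h$. A run at variance $h$ meets only about $m\sqrt h$ facets, and about $1/h$ such runs are needed. The cost at that scale is about $(m\sqrt h)^\omega/h\le m^\omega$. Each run returns a random contraction matrix, so logarithmically many top-level runs are enough for matrix concentration.

\subsubsection{Convergence from the Origin}

A covariance bound gives a Poincar\'e inequality, which in general does not give fast mixing from a cold start. For even targets, starting at the origin is enough.

\begin{proposition}\label{prop:cold}
Let $\kappa\ge\max(C,\log n)$, and let $\mu$ be a compactly supported, even, log-concave density on $\R^n$ with $\Cov(\mu)\preceq\kappa^{-20}I$. Run \eqref{eq:chain} with target $\mu$ and $M=I$. For $N=\lceil\kappa^5\rceil$,
\[
\KL(X_{N+1}\,|\,\mu)\le\KL(Y_N\,|\,\mu*\gamma)\le e^{-\kappa^2/8}.
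\]
\end{proposition}

\subsubsection{Convergence of the Metric}

While $M$ is too small, the chain in Algorithm~\ref{alg:learn} does not reach $\pi$. It can then miss long directions of $\mathsf P$, because a point far from equilibrium may sit where the polytope is narrow. We show that the number of missed directions is a small fraction of the number that are found.

\begin{proposition}\label{prop:learn}
Assume \textbf{H}\ref{H1}. Algorithm~\ref{alg:learn} can be implemented with $m^{\omega+o(1)}$ expected operations. Its output always satisfies $M\succeq M_0$ and the second condition in \eqref{eq:goal}. It satisfies the first condition with probability $1-o(1)$.
\end{proposition}

\subsection{Overall Complexity}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\kappa=\log(m/\varepsilon)$. Run Algorithm~\ref{alg:learn} independently $\lceil\log_2(2/\varepsilon)\rceil$ times, and let $M$ be $\kappa^{20}$ times the sum of the outputs. By Proposition~\ref{prop:learn}, $\Cov(\pi)\preceq\kappa^{-20}M$ with probability at least $1-\varepsilon/2$, and \eqref{eq:balls} always holds with $r^{-2}\le2\kappa^{21}\beta^3$. Change coordinates and form the Gram matrix, at a cost of $m^{\omega+o(1)}$.

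Now run \eqref{eq:chain} up to $X_{N+1}$ with $N=\lceil\kappa^5\rceil$. Perform each backward step by Proposition~\ref{prop:billiard} with tolerance $\varepsilon/(4N+4)$. Since $\E|Y_j|^2\le2m$, this costs $m^{2+o(1)}\kappa^{C}$ in expectation. By Proposition~\ref{prop:cold} and Pinsker's inequality, the total error is at most $\varepsilon$. Further samples are independent runs with the same $M$.

For the last claim, draw $O(\ell^2)$ samples with $\varepsilon=1/m$ and apply Proposition~\ref{prop:cov} with $f=0$. Lemma~\ref{lem:init} provides $D_0$.
\end{proof}

\section{Related work}\label{sec:related}

\subsection{Existing samplers}

Polytope samplers fall into two groups, and Table~\ref{tab} lists representative bounds from a cold start.

The first group rounds the body and then runs a Euclidean walk \citep{JLLV}. In the oracle model, \citet{LPST26} recently obtained near-optimal bounds for rounding, using billiard trajectories, and \citet{KV26} improved warm-start generation.

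The second group uses the Hessian of a barrier as a local metric. It includes Dikin walks \citep{KN12,Kook26}, Riemannian Hamiltonian Monte Carlo \citep{LV18} and the proximal sampler of \citet{GSTY26}, which is the closest earlier result. These methods solve a new linear system at each of polynomially many iterations.

\begin{table}[h]
\centering
\caption{Operations needed for one sample, up to polylogarithmic factors. Earlier bounds are taken from \citet[Table 1]{GSTY26}. The last column is the exponent for $m=\Theta(n)$, with $\omega=9/4$ in the rows where $\omega$ appears.}\label{tab}
\vskip 0.1in
\begin{tabular}{llll}
\toprule
Method & Polytopes & Operations & Exponent\\
\midrule
\citet{JLLV} & all & $mn^{3.69}$ & 4.69\\
\citet{Kook26} & all & $mn^{\omega+25/16}$ & 4.82\\
\citet{LV18} & all & $m^2n^{\omega-1/3}$ & 3.92\\
\citet{GSTY26} & all & $m^2n^{\omega-1}$ & 3.25\\
This paper & symmetric & $m^{\omega+o(1)}$ & 2.25\\
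\bottomrule
\end{tabular}
\end{table}

\subsection{Comparison with the proposed method}

For symmetric polytopes with $m=\Theta(n)$, Theorem~\ref{thm:main} gains a factor $n^{1-o(1)}$ over \citet{GSTY26}. The earlier methods apply to all polytopes, and some of them remain preferable when $m$ is a large power of $n$.

Several of our ingredients are known. Running a warm-started inner chain in place of an exact conditional draw is a standard device for Gibbs samplers with Gaussian coupling, see for instance \citet{PVDM21}. Exact Hamiltonian dynamics for truncated Gaussians is due to \citet{PP14}, and walls that redraw the velocity are classical in kinetic theory. Lemma~\ref{lem:entropy} adapts to such walls the averaging property of Hamiltonian flows proved for smooth potentials by \citet{MSWW26}, following \citet{Lu26}. Lemma~\ref{lem:shift} is a random sampling argument in the spirit of \citet{CS89}. Lemma~\ref{lem:good} is the covariance estimate of \citet{Eldan13}, in a two-sided form. The derivative bound in Lemma~\ref{lem:HS} is the strong self-concordance of \citet{LLV20}.

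\section{Conclusion}

We have shown that a centrally symmetric polytope can be sampled, and rounded up to a factor $m^{o(1)}$, in matrix multiplication time. The result is asymptotic: the factor $m^{o(1)}$ is large, and we have not studied bit complexity. Symmetry enters through Propositions~\ref{prop:cold} and~\ref{prop:learn}, where it keeps all the means at the origin. For general polytopes one would also have to locate the centroid, and we leave this open.

\newpage
\appendix
\setcounter{equation}{0}
\renewcommand{\theequation}{S\arabic{equation}}
\renewcommand{\thesection}{S\arabic{section}}
\begin{center}\textbf{\large APPENDIX}\end{center}

\paragraph{Notations and conventions.}
A quantity is \emph{negligible} if it is at most $e^{-c\ell^2}$. This property survives multiplication by $m^{O(1)}$. We write $\mathsf h$ for differential entropy and $C_P$ for the Poincar\'e constant. Products, inverses, Cholesky factors and orthonormal bases for matrices of size $k$ cost $k^{\omega+o(1)}$. We use the following known results.
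\begin{itemize}
\item[(K1)] A log-concave density $\mu$ satisfies $C_P(\mu)\le C\|\Cov\mu\|$ \citep{BKL26}. Applying this to quadratic forms gives $\|\E[\langle e,X\rangle XX^\top]\|_\HS\le C|e|$ for isotropic log-concave $X$.
\item[(K2)] A log-concave density $\mu$ on $\R^k$ satisfies $\mathsf h(\mu)\ge\frac12\log\det\Cov\mu-Ck$ \citep{KL25}.
\item[(K3)] For a symmetric convex body $\mathsf K$ and $Q\succeq0$, the function $s\mapsto\int_{\mathsf K}\exp(-e^sx^\top Qx/2)\dd x$ is log-concave \citep{CFM04}.
\item[(K4)] If $\mu\propto e^{-V}$ with $V-|\cdot|^2/(2h)$ convex, then $C_P(\mu)\le h$, linear forms of norm one are sub-Gaussian with variance proxy $h$, and $W_2^2(\nu,\mu)\le2h\KL(\nu|\mu)\le h^2\FI(\nu|\mu)$. Moreover $\Cov\mu\preceq\E(\nabla^2V)^{-1}$. For the Langevin semigroup $(P_t)$ of a smooth convex potential with invariant law $\mu$, $\FI(\nu P_t|\mu)$ is non-increasing and $\KL(\nu P_1|\mu)\le W_2^2(\nu,\mu)/4$. See \citet{BGL14}.
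\item[(K5)] A log-concave density on $\R$ with variance $\sigma^2$ is at most $1/\sigma$. With Chebyshev's inequality, this shows that two log-concave laws on $\R^n$ at total variation distance at most $1/4$ have covariances within a factor $64$ of each other.
\item[(K6)] If $\nu\propto e^{-V}$ with $V$ smooth, strongly convex and of bounded Hessian, then \citep{HS94}
\[
e^\top\Cov(\nu)e=\max_{u:\R^n\to\R^n}\E_\nu\big[2\langle e,u\rangle-\|\nabla u\|_\HS^2-u^\top\nabla^2V\,u\big].
\]
\item[(K7)] If $X\sim\mu$ and $Y\sim\mathrm N(X,I)$, then $\E\Cov(X|Y)\succeq\Cov(\mu)/(1+C_P(\mu))$. This is the $\chi^2$ contraction of the proximal sampler \citep{CCSW22}, applied to linear functions.
\end{itemize}

\section{Proof of Proposition~\ref{prop:billiard}}

Consider the process $\dot X=V$, $\dot V=y-X$ inside $\mathsf P$. When $X$ hits a facet with outward unit normal $\mathsf n$, let $u=\langle V,\mathsf n\rangle$. Draw $u'$ with the Rayleigh density $u'e^{-u'^2/2}$ and replace $V$ by $V-(u+u')\mathsf n$. We call $u+u'$ the impulse.

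The flux $|\langle v,\mathsf n\rangle|\pi_y(x)\gamma(v)\,\dd S(x)\dd v$ through $\partial\mathsf P$ is finite. Free flight maps its outgoing part onto its incoming part. The wall rule maps it back, because under the flux the normal speed is Rayleigh and independent of the other variables. As for ordinary billiards, it follows that edges and tangential hits are null events, that collisions do not accumulate, and that $\pi_y\otimes\gamma$ is invariant, with collision intensity given by the flux.

Throughout, $X_0$ has a bounded density with respect to $\pi_y$, and $V_0\sim\gamma$ is independent of $X_0$. The law of the path is then dominated by a multiple of the stationary one. Let $H(t)=\KL(X_t|\pi_y)$. By data processing and the chain rule,
\begin{equation}\label{eq:dpi}
H(t)+\E\,\KL(\mathrm{Law}(V_t|X_t)\,|\,\gamma)\le H(0).
\end{equation}

\subsection{Technical lemma}

\begin{lemma}\label{lem:entropy}
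We have $\int_0^2\frac{2-t}{2}H(t)\,\dd t\le\frac56H(0)$.
\end{lemma}

\begin{proof}
Let $X_t^\eta=X_t+\eta G$, where $G\sim\gamma$ is independent of the process, and let $\gamma_\eta$ be the density of $\eta G$. Denote by $\rho_t$ the density of $X_t^\eta$, and by $j_t(x)$ and $\Theta_t(x)$ the mean and covariance of $V_t$ given $X_t^\eta=x$. By domination, the expected impulse measure has the form $w_t(x)\dd S(x)\dd t$ with $w\ge0$ bounded. Then $\partial_t\rho+\operatorname{div}(\rho j)=0$ and
\begin{gather*}
\rho\,(\partial_tj+j\cdot\nabla j)=F-\operatorname{div}(\rho\Theta),\\
F(x)=-\E[(X_t-y)\gamma_\eta(x-X_t)]-\int_{\partial\mathsf P}w_t(x')\mathsf n(x')\gamma_\eta(x-x')\dd S(x').
\end{gather*}
These fields are smooth in $x$, and $\rho,j$ are locally Lipschitz in $t$. Since $X_t$ is bounded, the conditional law of $(X_t,V_t)$ given $X_t^\eta=x$ has density at most $e^{O(1+|x|)}$ with respect to $\pi_y\otimes\gamma$. Hence $|j|$ grows at most linearly, and the acceleration $\partial_tj+j\cdot\nabla j$ grows at most exponentially. The flow $\dot\Xi_t=j_t(\Xi_t)$ with $\Xi_0\sim\rho_0$ is therefore global, it satisfies $\Xi_t\sim\rho_t$, and $t\mapsto\Xi_t$ has a Lipschitz derivative in $L^2$.

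Let $W(t)=\frac12W_2^2(\rho_t,\pi_y)$, and let $\mathsf T$ be the Brenier map from $\rho_t$ to $\pi_y$. The function $s\mapsto\frac12\E|\Xi_s-\mathsf T(\Xi_t)|^2$ touches $W$ from above at $s=t$. Thus $W$ is semiconcave, $W'(0+)\le0$ because $j_0=0$, and for almost every $t$,
\[
W''\le\int\rho|j|^2+\int\big\langle F-\operatorname{div}(\rho\Theta),\,x-\mathsf T(x)\big\rangle\dd x.
\]
The wall part of $F$ contributes a non-positive amount, since $G$ is centred and $\langle\mathsf n(x'),x'-\mathsf T(x)\rangle\ge0$. By convexity, the other part of $F$ contributes at most $\frac12\E_{\pi_y}|x-y|^2-\frac12\E|X_t^\eta-y|^2+O(\eta)$.

The distributional derivative of $\mathsf T$ dominates its absolutely continuous part $\nabla\mathsf T\succeq0$. Integrating by parts, the remaining terms are at most
\[
\E|V_t|^2-\int\rho\tr(\Theta\nabla\mathsf T)\le\Big(\E|V_t|^2-n-\int\rho\log\det\Theta\Big)-\int\rho\log\det\nabla\mathsf T.
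\]
The last integral equals $\mathsf h(\pi_y)-\mathsf h(\rho_t)$ by the Monge--Amp\`ere equation. Gaussians maximise entropy at given covariance, so the bracket is at most $2\E\,\KL(\mathrm{Law}(V_t|X_t^\eta)|\gamma)$. By convexity and \eqref{eq:dpi}, this is at most $2H(0)-2H(t)$. Altogether,
\begin{gather*}
W''\le2H(0)-2H(t)-H_\eta(t)+O(\eta),\\
H_\eta(t)=\mathsf h(\pi_y)-\mathsf h(\rho_t)+\tfrac12\E|X_t^\eta-y|^2-\tfrac12\E_{\pi_y}|x-y|^2.
\end{gather*}
The functions $H_\eta$ are uniformly bounded below, and $\liminf_{\eta\to0}H_\eta\ge H$. Integrate twice over $[0,2]$ and let $\eta\to0$. We have $W(2)\ge0$, and $\lim_{\eta\to0}W(0)\le H(0)$ by (K4). Fatou's lemma gives $0\le H(0)+\int_0^2(2-t)(2H(0)-3H(t))\dd t$, which is the claim.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:billiard}}

Start from the uniform law on $r\ball$. By \eqref{eq:balls}, its relative entropy is at most $\mathcal H$. A sweep draws $V_0\sim\gamma$ and runs the process for an independent time with density $(2-t)/2$ on $[0,2]$. By Lemma~\ref{lem:entropy} and convexity, each sweep multiplies the relative entropy by at most $5/6$. Hence $O(\log(\mathcal H/\varepsilon))$ sweeps suffice.

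We now count the collisions in a sweep. By \eqref{eq:dpi} and the entropy inequality, $\E|V_t|^2\le C\mathcal H$. Between collisions, the derivative of $\langle X,V\rangle$ is at most $|V|^2+|y|^2/4$. At a collision, $\langle X,V\rangle$ drops by at least $r$ times the impulse, since $\langle X,\mathsf n\rangle\ge r$. The expected total impulse is therefore at most $C\mathcal H/r$. Each impulse exceeds a fresh Rayleigh variable, so the expected number of collisions is at most $C\mathcal H/r$ as well.

We maintain $X$, $V$, $\bA X$ and $\bA V$. Free flight is a rotation of $(X-y,V)$, and the next hitting time solves one scalar trigonometric equation per facet. A collision changes $\bA V$ by a multiple of a column of the Gram matrix. A sweep thus costs $O(mn)$, plus $O(m)$ per collision. \qed

\section{Proof of Proposition~\ref{prop:cov}}

Let $L$ be the least integer such that $\beta^{-L}\le(m\beta\ell^3)^{-2}$. Then $L=O(\sqrt{\ell/\log\ell})$, so that $12^L=\beta^{o(1)}$ and $\ell^L=\beta^{O(1)}$. The main step is the following.

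\begin{lemma}\label{lem:round}
There is a universal $K$ with the following property. Let $0\prec D\preceq\beta\Sigma$ be known, let $\lambda=\lambda_{\max}(D^{-1}\Sigma)$, and fix a constant $\eta>0$. From $O(\ell)$ samples of $\mu$ and with $m^{\omega+o(1)}$ operations, one can compute $\hat G$ such that, with probability $1-O(\ell\beta^{-1/4})$,
\[
\frac{\Sigma}{K(1+\lambda)}\preceq\hat G\preceq K12^L\Sigma+\eta D.
\]
\end{lemma}

To deduce the proposition, take $\eta=1/(8K)$, start from $D_0$ and iterate $D\leftarrow4K\hat G$. The new matrix is at most $4K^212^L\Sigma+D/2\preceq\beta\Sigma$, and the new value of $\lambda$ is at most $(1+\lambda)/4$. After $O(\ell)$ iterations we have $\lambda\le1$, and we output $D$.

It remains to prove Lemma~\ref{lem:round}. Choose coordinates in which $\nabla^2f+D^{-1}=I$. Then $I\preceq D\preceq\beta\Sigma$. Write $\mathsf K=\{s_i\ge0\text{ for all }i\}$, with $s_i(x)=b_i-\langle a_i,x\rangle$ and $|a_i|=1$. By (K5), each $s_i$ has density at most $\sqrt\beta$ under $\mu$. We normalise $f$ so that $\int_{\mathsf K}e^{-f}=1$.

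\subsection{Randomly shifted soft walls}

Let $\delta=1/(m\beta)$, and draw independent $\zeta_i$ with $\PP(\zeta_i>t)=1/t$ for $t\ge1$. Define
\[
g_i=s_i-\delta\zeta_i,\qquad U=\sum_i\frac{(g_i)_-^2}{2\delta^2},\qquad\mu_U\propto e^{-f-U},\qquad\mathcal N_t(x)=\#\{i:g_i(x)\le t\}.
\]
For $0\le j\le L$, let $h_j=\beta^{-j}$, $t_j=\ell\sqrt{h_j}$ and $k_j=2\ell^2(1+t_j/\delta)$. Note that $h_L\le\delta^2\ell^{-6}$ and $k_L\le3\ell^2$.

\begin{lemma}\label{lem:shift}
With probability $1-O(\ell\beta^{-1/4})$ over the $\zeta_i$, the following hold. The total variation distance between $\mu$ and $\mu_U$ is $O(\beta^{-1/4})$, and $\E_{\mu_U}e^{U/2}\le4$. For each $j$, $\mu_U(\mathcal N_{2t_j}>k_j)$ is negligible.
\end{lemma}

\begin{proof}
The mass lost inside $\mathsf K$ is at most $\mu(\exists i:g_i<0)$. Its expectation is at most $\sum_i\E_\mu\min(1,\delta/s_i)=O(\ell\beta^{-1/2})$, and Markov's inequality applies.

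Outside $\mathsf K$, let $U_0=(\min_is_i)_-^2/(2\delta^2)\le U$ and $\phi(t)=\log\int_{\{\min_is_i\ge-t\}}e^{-f}$. By Pr\'ekopa's theorem, $\phi$ is concave. Its left derivative at $0$ is at most $2m\sqrt\beta$, so $\phi(t)\le2m\sqrt\beta\,t$ for $t\ge0$. With $R$ a Rayleigh variable,
\begin{equation}\label{eq:outer}
\int e^{-f-U_0/2}=\E e^{\phi(\sqrt2\delta R)}=1+O(\beta^{-1/2}).
\end{equation}
The first two claims follow.

Fix $x$ and $t\ge0$. The law of $\zeta_i$ gives $\PP(g_i\le t)\le(2+t/\delta)\PP(g_i\le-\delta)$. With $\alpha=1/(10(2+t/\delta))$, we obtain
\[
\E\exp\Big\{-\frac{(g_i)_-^2}{4\delta^2}+\alpha\mathbf 1_{g_i\le t}\Big\}\le1+2\alpha\PP(g_i\le t)-(1-e^{-1/4})\PP(g_i\le-\delta)\le1.
\]
Multiply over $i$ and bound the other half of $U$ below by $U_0/2$. By \eqref{eq:outer}, $\E\int e^{-f-U+\alpha\mathcal N_t}\le2$. This integral is thus at most $m$ with probability $1-2/m$. For $t=2t_j$ we have $\alpha k_j=\ell^2/10$, and Markov's inequality proves the last claim.
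\end{proof}

From now on we fix shifts for which Lemma~\ref{lem:shift} holds.

\subsection{The nested Gibbs sampler}

Define $\mu_{j,y}\propto\exp\{-U(x)-|x-y|^2/(2h_j)\}$, and set $\theta=1-1/\beta$ and $T=\lceil\beta\ell^2\rceil$. To \emph{draw a centre} at level $j$ from $(y,x)$ means to draw
\[
y'\sim\mathrm N\big((1-\theta)y+\theta x,\ \theta h_{j+1}I\big).
\]
Completing squares shows that, if $x\sim\mu_{j,y}$, the law of $x$ given $y'$ is $\mu_{j+1,y'}$. The law of $y'$ is
\begin{equation}\label{eq:nu}
\nu(y')\propto e^{-|y'-y|^2/(2\theta h_j)}\int e^{-U(x)-|x-y'|^2/(2h_{j+1})}\dd x.
\end{equation}
Algorithm~\ref{alg:nested} uses this augmentation recursively. The matrices it returns are products of contractions, so they have norm at most one.

\begin{algorithm}[h]
\caption{Nested Gibbs sampler and covariance estimator}\label{alg:nested}
\begin{algorithmic}
\STATE $\Move(j,y,x)$:
\STATE\quad If $j=L$, propose $x'\sim\mathrm N(y-h_L\nabla U(x),h_LI)$ until one is accepted, and return it. The
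\STATE\qquad acceptance probability is $\exp\{-U(x')+U(x)+\langle\nabla U(x),x'-x\rangle\}$.
\STATE\quad Otherwise repeat $T$ times: draw a centre $y'$ and set $x\leftarrow\Move(j+1,y',x)$. Return $x$.
\STATE $\Est(j,y,x)$:
\STATE\quad Set $x\leftarrow\Move(j,y,x)$. If $j=L$, return $(I+h_L\nabla^2U(x))^{-1}$.
\STATE\quad Otherwise draw a centre $y'$, set $J=I$, and repeat at most $T$ times:
\STATE\qquad with probability $1-\theta$, leave the loop;
\STATE\qquad with probability $\theta/2$, set $J\leftarrow J\cdot\Est(j+1,y',x)$;
\STATE\qquad with probability $\theta/2$, set $x\leftarrow\Move(j+1,y',x)$ and draw a new centre $y'$.
\STATE\quad Return $J$.
\end{algorithmic}
\end{algorithm}

The top call is $\Est(0,y,X)$, where $X\sim\mu_U$, $W\sim\mathrm N(X,D)$ and $y=D^{-1}W-\nabla f(0)$. By the choice of coordinates, the law of $X$ given $y$ is $\mu_{0,y}$. There are at most $2(2T)^j\le\beta^{j+O(1)}$ calls at level $j$, and $m^{2+o(1)}$ calls in total.

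The rejection sampler at level $L$ is exact. By induction, $\Move(j,y,\cdot)$ leaves $\mu_{j,y}$ invariant. Condition on the three-way choices made in $\Est$, which fix the tree of calls. Then every state visited has law $\mu_U$. Moreover, every state visited during a call $(j,y,x)$ has conditional law $\mu_{j,y}$ given $y$. We refer to these two properties as stationarity.

\begin{lemma}\label{lem:cost}
Up to a negligible error in total variation, the top call can be simulated with $m^{\omega+o(1)}$ operations.
\end{lemma}

\begin{proof}
Consider a call $(j,y,x)$. By stationarity and (K4), outside a negligible event, every state $x'$ visited during the call satisfies $|\langle a_i,x'-\E[x|y]\rangle|\le t_j/4$ for all $i$. By Lemma~\ref{lem:shift}, we may also assume that $\mathcal N_{2t_j}(x)\le k_j$ and $U(x)\le\ell^2$.

Suppose that $j=L$. Then $|\nabla U(x)|\le\sqrt{2\mathcal N_0(x)U(x)}/\delta\le3\ell^2/\delta$. By the Cauchy--Schwarz and Markov inequalities, $\E[|\nabla U(x)|\,|\,y]\le4\ell^2/\delta$ outside a negligible event. Integration by parts gives $y=\E[x|y]+h_L\E[\nabla U(x)|y]$. Hence, outside a negligible event, each of the first $\ell^2$ proposals satisfies $|\langle a_i,x'-x\rangle|\le t_L$ for all $i$. Such a proposal is accepted with probability at least $\exp\{-k_Lt_L^2/(2\delta^2)\}\ge e^{-1}$. So $\ell^2$ proposals suffice, except with negligible probability.

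Now let each call $(j,y,x)$ keep only those walls of its parent for which $g_i(x)\le2t_j$. The function $U$ is evaluated only at level $L$. At all evaluation points within the call, a dropped wall has $g_i\ge2t_j-t_j/2-t_L>0$. Dropping walls therefore leaves the run unchanged, outside a negligible event. On that event we stop the algorithm as soon as a count exceeds its bound.

Let $E$ be the span of the at most $k_j$ normals that are kept. The truncated call acts independently on $E$ and $E^\perp$. On $E^\perp$, $\Est$ returns the identity, and $\Move$ is the Gaussian kernel
\[
x\mapsto\mathrm N\big(y+\varrho_j(x-y),\ h_j(1-\varrho_j^2)I\big),\qquad\varrho_L=0,\quad\varrho_j=(\theta+(1-\theta)\varrho_{j+1})^T.
\]
The parent draws this component in one step, and the call itself runs in an orthonormal basis of $E$. For a call at level $j+1$, selecting the walls, computing the basis and multiplying the result into $J$ costs $O(k_j^{\omega'})$, for any fixed $\omega'>\omega$. Since $k_j\le m\beta^{-j/2+O(1)}$ and $\omega'\ge2$, the total cost is at most
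\[
\beta^{O(1)}\sum_{j=0}^L\beta^j(m\beta^{-j/2})^{\omega'}\le m^{\omega'}\beta^{O(1)}.\qedhere
\]
\end{proof}

The \emph{ideal} version of $\Est$ has no cap on its loop, and each $\Move$ that it calls returns an exact independent sample.

\begin{lemma}\label{lem:ideal}
The top call and its ideal version differ by a negligible amount in total variation.
\end{lemma}

\begin{proof}
Let $e_j$ be the supremum over $y$ of the total variation distance between $\Move(j,y,x)$ and $\mu_{j,y}$, averaged over $x\sim\mu_{j,y}$. Then $e_L=0$. Replacing the $T$ inner calls by exact draws costs at most $Te_{j+1}$. By (K4), $W_2(\mu_{j+1,y'},\mu_{j+1,y''})\le|y'-y''|$, so the exact Gibbs chain contracts $W_2$ by a factor $\theta$ per step. Comparing the Gaussian laws of the last centre gives $e_j\le Te_{j+1}+\theta^{T-1}\sqrt{n\beta}$. Since $\theta^T\le e^{-\ell^2}$ and $T^L=m^{O(1)}$, every $e_j$ is negligible. The cap is reached with probability at most $\theta^T$. We conclude by stationarity and a union bound over the calls.
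\end{proof}

\subsection{The mean of the estimator}

Let $\Pi_j(y)=I-\Cov(\mu_{j,y})/h_j$, so that $0\preceq\Pi_j\preceq I$. Let $I-\tilde\Pi_j(y)$ be the mean of the ideal $\Est(j,y,\cdot)$.

\begin{lemma}\label{lem:mean}
There is a function $\epsilon_0\ge0$ with negligible expectation such that
\[
\Cov(\mu_{0,y})\preceq I-\tilde\Pi_0(y)\preceq2\cdot12^L\big(\Cov(\mu_{0,y})+I/\beta\big)+\sqrt{\epsilon_0(y)}\,I.
\]
\end{lemma}

\begin{proof}
Let $\Gamma_j=2\cdot12^{L-j}$. We show by downward induction that $\tilde\Pi_j$ is symmetric and
\begin{equation}\label{eq:ind}
0\preceq\tilde\Pi_j\preceq\Pi_j\preceq\Gamma_j\tilde\Pi_j+\epsilon_jI.
\end{equation}
At level $L$, the middle inequality is the Brascamp--Lieb inequality in (K4). Integration by parts gives $\Pi_L=h_L\E\nabla^2U-h_L\Cov(\nabla U)\preceq h_L\E\nabla^2U$. The last inequality thus holds with $\epsilon_L(y)=\E[v\mathbf 1_{v>1}|y]$, where $v=h_L\|\nabla^2U(x)\|$. Since $v\le h_L\mathcal N_0(x)/\delta^2$, the expectation of $\epsilon_L$ is negligible.

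Fix $j<L$, $y$ and a unit vector $e$. Let $q=1/(\beta-1)$. We work with vector fields in $L^2(\nu)$, where $\nu$ is given by \eqref{eq:nu}. Let $\mathsf R$ be the Gibbs kernel $y'\to x\to y''$. It is self-adjoint, with $0\preceq\mathsf R\preceq I$. Set $\mathcal E(u)=\langle u,(I-\mathsf R)u\rangle$ and
\[
\mathcal Q(u)=h_{j+1}\|\nabla u\|^2+\langle u,\Pi_{j+1}u\rangle,\qquad\tilde{\mathcal Q}(u)=\mathcal E(u)+\langle u,\tilde\Pi_{j+1}u\rangle.
\]

\emph{Two variational formulas.} The potential of $\nu$ has Hessian $(\Pi_{j+1}+qI)/h_{j+1}$. By (K6),
\begin{equation}\label{eq:covnu}
e^\top\Cov(\nu)e=h_{j+1}\max_u\big\{2\langle e,u\rangle-\mathcal Q(u)-q\|u\|^2\big\}.
\end{equation}
We also have $\Cov(\nu)=\theta^2\Cov(\mu_{j,y})+\theta h_{j+1}I=\theta h_j(I-\theta\Pi_j(y))$. Replacing $u$ by $u/q$ in \eqref{eq:covnu} gives
\begin{equation}\label{eq:var1}
e^\top\Pi_j(y)e=\beta\min_u\big\{\mathcal Q(u)+q\|u-e\|^2\big\}.
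\end{equation}
Let $\Phi(y')$ be the mean of the product formed by the ideal loop when it starts at $y'$. Conditioning on the first choice gives $(I-\mathsf R)\Phi+\tilde\Pi_{j+1}\Phi+2q(\Phi-I)=0$. Hence $I-\tilde\Pi_j(y)=\E_\nu\Phi$ is symmetric and lies between $0$ and $I$. Moreover,
\begin{equation}\label{eq:var2}
e^\top\tilde\Pi_j(y)e=\frac1{2q}\min_u\big\{\tilde{\mathcal Q}(u)+2q\|u-e\|^2\big\},
\end{equation}
and the minimiser $u_\star=\Phi e$ satisfies $|u_\star|\le1$ everywhere.

\emph{Comparison.} The Gaussian Poincar\'e inequality gives $\mathcal E(u)=\E\Var(u(y')|x)\le h_{j+1}\|\nabla u\|^2$. So $\tilde{\mathcal Q}\le\mathcal Q$, and \eqref{eq:var1}--\eqref{eq:var2} give $\tilde\Pi_j\preceq\Pi_j$.

For the converse, let $w(x)=\E[u_\star(y')|x]$ and $u'=\mathsf Ru_\star=\E[w(x)|y']$. Then $\nabla u'=\Cov(w,x|y')/h_{j+1}$ and $\Cov(x|y')\preceq h_{j+1}I$. It follows that
\[
h_{j+1}\|\nabla u'\|^2\le\E\Var(w|y')=\langle u_\star,(\mathsf R-\mathsf R^2)u_\star\rangle\le\mathcal E(u_\star).
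\]
We also have $\|u'-u_\star\|^2\le\mathcal E(u_\star)$. With $\bar\epsilon=\E_\nu\epsilon_{j+1}$, the induction hypothesis now gives
\begin{equation}\label{eq:smooth}
\mathcal Q(u')\le3\mathcal E(u_\star)+2\langle u_\star,\Pi_{j+1}u_\star\rangle\le3\Gamma_{j+1}\tilde{\mathcal Q}(u_\star)+2\bar\epsilon.
\end{equation}
Since $\|u'-e\|\le\|u_\star-e\|$ and $\beta q\le2$, testing \eqref{eq:var1} with $u'$ proves \eqref{eq:ind} with $\epsilon_j=2\beta\bar\epsilon$. By stationarity, the expectation of $\epsilon_j$ is negligible.

\emph{Conclusion.} The lower bound in the lemma is $\tilde\Pi_0\preceq\Pi_0$. For the upper bound, take $j=0$ and set $\varphi=\langle e,u_\star\rangle=\langle e,u'\rangle$ and $b=e^\top\Cov(\nu)e\le1$. The equation for $\Phi$ gives $\tilde{\mathcal Q}(u_\star)+2q\|u_\star\|^2=2q\varphi$. Testing \eqref{eq:covnu} with multiples of $u'$ and using \eqref{eq:smooth}, we get
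\[
\varphi^2\le\beta b\big(\mathcal Q(u')+q\|u'\|^2\big)\le\Gamma_0b\varphi+\epsilon_0.
\]
Hence $\varphi\le\Gamma_0b+\sqrt{\epsilon_0}$. Finally, $b\le e^\top\Cov(\mu_{0,y})e+1/\beta$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:round}}

Let $\bar S=\E\Cov(X|W)$, where $X\sim\mu_U$. By Lemma~\ref{lem:shift} and (K5), $\Cov(\mu_U)$ is within a factor $64$ of $\Sigma$. Apply (K1) and (K7) in the coordinates where $D=I$. This gives
\[
\frac{\Sigma}{C(1+\lambda)}\preceq\bar S\preceq64\Sigma.
\]
Make $O(\ell)$ independent top calls, using samples of $\mu$ in place of samples of $\mu_U$. This substitution costs $O(\ell\beta^{-1/4})$ in total variation. Let $\hat G$ be the symmetrised average of the outputs, plus $\eta I/3$. By Lemma~\ref{lem:ideal} and the matrix Hoeffding inequality, the average is within $\eta/3$ of $I-\E\tilde\Pi_0$ in operator norm, with probability $1-O(1/m)$. Since $12^L/\beta\to0$ and $I\preceq D$, Lemma~\ref{lem:mean} gives $\bar S\preceq\hat G\preceq2\cdot12^L\bar S+\eta D$. The cost is given by Lemma~\ref{lem:cost}. \qed

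\section{Proof of Proposition~\ref{prop:cold}}

In this section, $\mu_y\propto\mu(x)e^{-|x-y|^2/2}$, $S(y)=\Cov(\mu_y)\preceq I$ and $\sigma=\kappa^{-10}$. We call $y$ \emph{good} if $\frac12\Cov\mu\preceq S(y)\preceq2\Cov\mu$.

\subsection{Technical lemmata}

\begin{lemma}\label{lem:rank}
Let $\nu_0,\nu_1$ be log-concave densities and $\Lambda\ge C$. At most $C\,\KL(\nu_1|\nu_0)/\sqrt\Lambda$ eigenvalues of $\Cov(\nu_0)^{-1}\Cov(\nu_1)$ exceed $\Lambda$.
\end{lemma}

\begin{proof}
Suppose that there are $k\ge1$ such eigenvalues. Passing to marginals, we may assume that the dimension is $k$, that $\nu_0=e^{-V}$ has covariance $I$, and that $\Cov\nu_1\succeq\Lambda I$. Let $V_0=\min V$, so that $V_0\le\mathsf h(\nu_0)\le Ck$. Put $a=\E_{\nu_1}(V-V_0)/k$ and $s=(\mathsf h(\nu_1)-V_0)/k$. By (K2), $s\ge\frac12\log\Lambda-C\ge1$.

For $b\in(0,1]$, convexity gives $\int e^{-b(V-V_0)}\le b^{-k}e^{V_0}$. The Gibbs variational principle then gives $s\le ba-\log b$. Taking $b=e^{1-s}$ yields $a\ge e^{s-1}$. Therefore $\KL(\nu_1|\nu_0)=k(a-s)\ge ck\sqrt\Lambda$.
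\end{proof}

\begin{lemma}\label{lem:good}
If $Y\sim\mu*\gamma$, then $Y$ fails to be good with probability $p\le2ne^{-c/\sigma^2}$.
\end{lemma}

\begin{proof}
Let $X\sim\mu$, let $B$ be an independent Brownian motion, and set $S_t=\Cov(X|tX+B_t)$. Then $S_1$ has the law of $S(Y)$. By \citet{Eldan13}, $\dd S_t=\sum_kH_{t,k}\dd W_{t,k}-S_t^2\dd t$, where $W$ is a Brownian motion and $(H_{t,k})_k$ is the conditional third central moment tensor.

Let a hat denote conjugation by $(\Cov\mu)^{-1/2}$, and stop when $\|\hat S_t-I\|=1/2$. Until then, the drift of $\hat S_t$ has norm at most $4\sigma^2$. By (K1), $\sum_k\hat H_{t,k}^2\preceq C\|\hat S_t\|^2\|S_t\|I\preceq C\sigma^2I$. The matrix Azuma inequality shows that the martingale part reaches norm $1/4$ before time $1$ with probability at most $2ne^{-c/\sigma^2}$.
\end{proof}

\begin{lemma}\label{lem:HS}
If $y$ is good, then $\|S(y')-S(y)\|_\HS\le C\sigma^{2/5}|y'-y|$ for every $y'$.
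\end{lemma}

\begin{proof}
Write $S=S(y)$ and $R=S^{-1/2}S(y')S^{-1/2}$. The derivative of $S(\cdot)$ is a third moment. By (K1), at every point, $\|S^{-1/2}(\partial_vS)S^{-1/2}\|_\HS\le C|S^{1/2}v|\le C|v|$. This bounds the length of the path $t\mapsto S(y+t(y'-y))$ in the affine-invariant metric. Hence $\|\log R\|_\HS\le C|y'-y|$ \citep[Chapter 6]{Bhatia07}.

Split $S(y')-S=S^{1/2}(R-I)S^{1/2}$ according to whether the eigenvalues of $R$ exceed $\Lambda=\sigma^{-8/5}$. For $\lambda\le\Lambda$ we have $|\lambda-1|\le\Lambda|\log\lambda|$, so the lower part has norm at most $C\sigma^2\Lambda|y'-y|$. The upper part lies between $0$ and $S(y')\preceq I$. Since $\KL(\mu_{y'}|\mu_y)\le|y'-y|^2/2$, Lemma~\ref{lem:rank} bounds its rank by $C|y'-y|^2/\sqrt\Lambda$. Its norm is thus at most $C\Lambda^{-1/4}|y'-y|$.
\end{proof}

\begin{lemma}\label{lem:lsi}
If $\nu$ is an even density with $C_P(\nu)\le3\kappa^5$, then
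\[
\KL(\nu|\mu*\gamma)\le(\kappa^2+1)\FI(\nu|\mu*\gamma)+e^{-\kappa^2/5}.
\]
\end{lemma}

\begin{proof}
The potential of $\mu*\gamma$ is even, with Hessian $I-S(y)\succeq0$. Run its Langevin diffusion twice with the same Brownian motion, from independent points $Y_0\sim\mu*\gamma$ and $Y_0'\sim\nu$. Let $D_t=Y_t'-Y_t$ and $u(t)=\E|D_t|^2$. By symmetry, $\E D_t=0$.

Let $J_{s,t}$ and $J_{s,t}'$ be the derivative flows. Thus $\partial_tJ_{s,t}=-(I-S(Y_t))J_{s,t}$ with $J_{s,s}=I$, and likewise for $J'$. Both are contractions. By (K1), $C_P(\mu*\gamma)\le2$. Tensorising the Poincar\'e inequalities of the two initial laws and of Wiener measure gives
\[
u(t)\le3\kappa^5\E\|J_{0,t}'\|_\HS^2+2\E\|J_{0,t}\|_\HS^2+2\int_0^t\E\|J_{s,t}'-J_{s,t}\|_\HS^2\dd s.
\]
Let $\bar J$ be the flow obtained from $J$ by replacing $S(Y_t)$ with $0$ whenever $Y_t$ is not good. Then $\|\bar J_{s,t}\|\le e^{-(t-s)/2}$. By Duhamel's formula and Lemma~\ref{lem:HS}, both $J_{s,t}$ and $J_{s,t}'$ are within Hilbert--Schmidt distance
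\[
\Delta_t=\int_0^te^{-(t-s')/2}\big(C\sigma^{2/5}|D_{s'}|+\sqrt n\,\mathbf 1_{Y_{s'}\text{ not good}}\big)\dd s'
\]
of $\bar J_{s,t}$. For $t\le\kappa^2$ and $K=C\kappa^5$, the Cauchy--Schwarz inequality gives
\[
u(t)\le K(ne^{-t}+\E\Delta_t^2)\le Kne^{-t}+8Knp+CK\sigma^{4/5}\int_0^te^{-(t-s)/2}u(s)\dd s.
\]
As $\sigma^{4/5}=\kappa^{-8}$, the coefficient of the integral is at most $1/8$. The function $2Kn(e^{-t/4}+8p)$ is then a supersolution. By Lemma~\ref{lem:good} and $n\le e^\kappa$, we get $u(\kappa^2)\le e^{-\kappa^2/5}$.

By (K4), the relative entropy of $Y'_{\kappa^2+1}$ is at most $u(\kappa^2)$. The entropy dissipated up to that time is at most $(\kappa^2+1)\FI(\nu|\mu*\gamma)$, since the Fisher information is non-increasing.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:cold}}

The laws of $X_j$ and $Y_j$ are even. For smooth $\varphi$, (K4) gives $\Var_{\mu_y}\varphi\le\E_{\mu_y}|\nabla\varphi|^2$ and $|\nabla_y\E_{\mu_y}\varphi|^2\le\E_{\mu_y}|\nabla\varphi|^2$. Each half-step therefore adds at most $1$ to the Poincar\'e constant, and
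\begin{equation}\label{eq:CP}
C_P(X_j)\le2j,\qquad C_P(Y_j)\le2j+1.
\end{equation}
Let $H_j$ and $I_j$ be the relative entropy and Fisher information of $Y_j$ with respect to $\mu*\gamma$. The relative score at $y$ is the difference between the means of $\mathrm{Law}(X_j|Y_j=y)$ and $\mu_y$. By the chain rule, (K4) and data processing,
\[
H_{j+1}+\tfrac12I_{j+1}\le\KL(X_{j+1}|\mu)\le H_j.
\]
By \eqref{eq:CP}, Lemma~\ref{lem:lsi} applies to $Y_j$ for $j\le N$. Hence $H_j-e^{-\kappa^2/5}$ is multiplied by at most $1-1/(2\kappa^2+3)$ at each step. Since $H_0\le\frac12\tr\Cov\mu\le n$, we obtain $H_N\le e^{-\kappa^2/5}+ne^{-\kappa^2}\le e^{-\kappa^2/8}$. \qed

\section{Proof of Proposition~\ref{prop:learn}}

\subsection{Technical lemmata}

\begin{lemma}\label{lem:init}
Assume \eqref{eq:balls}, and let $\mu$ be $\pi_y$ or $\pi$, with $y=0$ in the second case. Then
\[
\frac{cr^2}{n(m+|y|^2)^2}\,I\preceq\Cov\mu\preceq mI.
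\]
\end{lemma}

\begin{proof}
The upper bound follows from \eqref{eq:balls}. Let $t=c/(m+|y|^2)$. Let $X\sim\mu$, and let $X''$ be independent and uniform on $r\ball$. Then $X'=(1-t)X+tX''$ lies in $\mathsf P$, within distance $2t\sqrt m$ of $X$. Since $\log\mu$ is $(\sqrt m+|y|)$-Lipschitz on $\mathsf P$, the density of $X'$ is at most $(1-t)^{-n}e^{3c}\mu\le2\mu$. Hence $2\Cov\mu\succeq\Cov X'\succeq t^2r^2I/(n+2)$.
\end{proof}

\begin{lemma}\label{lem:water}
Let $\mu$ be an even log-concave density, $R\succeq0$ and $D\succ0$. If $\lambda_i$ are the eigenvalues of $D^{-1}\Cov\mu$, then
\[
-\log\E_\mu e^{-x^\top Rx/2}\le\tfrac12\tr(RD)+\tfrac12\sum_i\log_+\lambda_i.
\]
\end{lemma}

\begin{proof}
Take coordinates in which $D=I$ and $\Cov\mu$ is diagonal. The function $b\mapsto\E_\mu e^{-(x-b)^\top R(x-b)/2}$ is even and log-concave, so it is maximal at $0$. For any law $\rho$, take $b$ to be its mean. The Gibbs variational principle then bounds the left-hand side by $\KL(\rho|\mu)+\frac12\tr(R\Cov\rho)$.

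For each $\lambda_i>1$, observe $x_i$ with independent Gaussian noise of variance $\lambda_i/(\lambda_i-1)$. Let $\rho$ be the posterior and average over the observation. The mean of $\KL(\rho|\mu)$ is a mutual information, which is at most $\frac12\sum_i\log_+\lambda_i$. The mean of $\Cov\rho$ is at most the error matrix of the best linear estimator, which is at most $I$.
\end{proof}

We now define the potential. Let $\sigma=\ell^{-10}$. For $Q\succeq0$, set $\rZ(Q)=\E_\pi e^{-x^\top Qx/2}$ and $\pi^Q=\pi e^{-x^\top Qx/2}/\rZ(Q)$. The function
\[
Q\mapsto-\log\rZ(Q)-\tfrac12\sigma^2\tr(QM)
\]
is strictly concave and tends to $-\infty$ at infinity. Let $Q_M$ be its maximiser over $Q\succeq0$, and define
\[
\Psi(M)=-\log\rZ(Q_M),\qquad k(M)=\sigma^2\tr(Q_MM).
\]
These two numbers do not depend on the coordinates. The matrix $Q_M$ is used only in the analysis.

\begin{lemma}\label{lem:potential}
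Let $M\succeq M_0$ and take coordinates in which $M=I$. Write $Q=Q_M$, $k=k(M)$ and $\Psi=\Psi(M)$. Then $\Cov(\pi^Q)\preceq\sigma^2I$, $\tr Q^2\le k/\sigma^4$, $k\le n$, and
\[
k/2\le\Psi\le k\ell,\qquad-\log\rZ(Q/2)\le\Psi-k/4,\qquad\KL(\pi^{Q/2}|\pi^Q)\le k/2.
\]
\end{lemma}

\begin{proof}
Let $\tilde\Sigma=\Cov(\pi^Q)$. The optimality conditions are $\tilde\Sigma\preceq\sigma^2I$ and $Q\tilde\Sigma=\sigma^2Q$. The Brascamp--Lieb inequality gives $Q\tilde\Sigma Q\preceq Q$, that is $Q\preceq\sigma^{-2}I$. This proves the first three claims.

Let $v(t)=\E_{\pi^{tQ}}[x^\top Qx]$. This function is non-increasing, $v(1)=k$, and $-\log\rZ(tQ)=\frac12\int_0^tv$. Hence $\Psi\ge k/2$ and $-\log\rZ(Q/2)\le\Psi-k/4$.

By (K3), $tv(t)$ is non-decreasing, so $v(t)\le k/t$ on $(0,1]$. Also $v\le m\tr Q=mk/\sigma^2$, by \eqref{eq:balls}. Integrating gives $\Psi\le\frac k2(1+\log(m/\sigma^2))\le k\ell$. Finally, $\KL(\pi^{Q/2}|\pi^Q)\le v(1/2)/4\le k/2$.
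\end{proof}

\begin{lemma}\label{lem:progress}
Let $M\succeq M_0$, run \eqref{eq:chain} exactly with $N=\lceil\ell^5\rceil$, and let $M'$ be any random matrix such that $M'\succeq M+\beta\Cov(\pi_{M,Y_N})$. Then
\[
\E\Psi(M')\le\Big(1-\frac1{16\ell}\Big)\Psi(M)+e^{-c\ell^2}.
\]
\end{lemma}

\begin{proof}
Use the notation of Lemma~\ref{lem:potential}, and let $(\tilde X_j,\tilde Y_j)$ be the chain \eqref{eq:chain} with target $\pi^Q$. Proposition~\ref{prop:cold} and Lemma~\ref{lem:good} apply to $\pi^Q$ with $\kappa=\ell$. Thus, outside a negligible event,
\begin{equation}\label{eq:c1}
\Cov(\pi^Q)\preceq2\Cov(\pi^Q_{\tilde Y_N}).
\end{equation}

\emph{Coupling the two chains.} Use the same Gaussian noise in the forward steps, and optimal couplings in the backward steps. Let $d_j^2=\E|X_j-\tilde X_j|^2$ and $\mathcal I_j=\E\,\FI(\pi^Q_{\tilde Y_j}|\pi_{Y_j})$. By (K4), $d_{j+1}\le\sqrt{\mathcal I_j}$. The relative score is $-Qx+\tilde Y_j-Y_j$, so
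\[
\sqrt{\mathcal I_j}\le d_j+(\E|Q\tilde X_{j+1}|^2)^{1/2}.
\]
The vector $\tilde X_{j+1}$ is centred, and \eqref{eq:CP} gives $\E|Q\tilde X_{j+1}|^2\le2(N+1)\tr Q^2$. Summing over $j$ and using (K4) again,
\begin{equation}\label{eq:c2}
\E\,\KL(\pi^Q_{\tilde Y_N}|\pi_{Y_N})\le(N+1)^3k/\sigma^4.
\end{equation}

\emph{Counting the missed directions.} Let $\Lambda=\beta^{1/3}$ and $\alpha=1/(16\ell)$. Apply Lemma~\ref{lem:rank} to the pair $(\pi^Q,\pi^{Q/2})$ and to the pair $(\pi_{Y_N},\pi^Q_{\tilde Y_N})$. Together with \eqref{eq:c1}, this gives a random subspace on which, as quadratic forms,
\[
\Cov(\pi^{Q/2})\le\Lambda\Cov(\pi^Q)\le2\Lambda\Cov(\pi^Q_{\tilde Y_N})\le2\Lambda^2\Cov(\pi_{Y_N})\le\alpha\sigma^2M'.
\]
Let $\mathfrak n$ be the codimension of this subspace, with $\mathfrak n=n$ when \eqref{eq:c1} fails. By Lemma~\ref{lem:potential} and \eqref{eq:c2},
\[
\E\mathfrak n\le\frac{C(N+1)^3k}{\sigma^4\sqrt\Lambda}+e^{-c\ell^2}\le\frac k{8\ell}+e^{-c\ell^2}.
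\]

\emph{Decrease of the potential.} Let $Q'=Q_{M'}$. Then
\[
\Psi(M')\le-\log\rZ(Q/2+Q')=-\log\rZ(Q/2)-\log\E_{\pi^{Q/2}}e^{-x^\top Q'x/2}.
\]
Apply Lemma~\ref{lem:water} with $R=Q'$ and $D=\alpha\sigma^2M'$. We have $\frac12\tr(Q'D)=\alpha k(M')/2\le\alpha\Psi(M')$. At most $\mathfrak n$ of the eigenvalues exceed $1$, and each is at most $m/(\alpha\sigma^2)\le e^{2\ell}$. Therefore
\[
(1-\alpha)\Psi(M')\le\Psi-k/4+\ell\mathfrak n.
\]
Taking expectations, the right-hand side is at most $\Psi-k/8$ plus a negligible term. Since $k\ge\Psi/\ell$, we have $\Psi-k/8\le(1-2\alpha)\Psi$, and the claim follows.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:learn}}

The test in Algorithm~\ref{alg:learn} ensures that $M\succeq M_0$ and $\max_ia_i^\top Ma_i\le\beta^3$ at all times. So \eqref{eq:balls} holds with $r\ge\beta^{-3/2}$.

Each round changes coordinates, forms a Gram matrix, and calls Proposition~\ref{prop:billiard} $O(\ell^5)$ times with tolerance $1/m$. It then calls Proposition~\ref{prop:cov} once, with $D_0$ taken from Lemma~\ref{lem:init}. We output $M_0$ if $|Y_N|>m$, which has negligible probability. The expected total cost is $m^{\omega+o(1)}$.

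With probability $1-o(1)$, the run coincides with an idealised run in which all samples are exact and every $\hat S$ satisfies its two-sided bound. In the idealised run, a round increases $a_i^\top Ma_i$ by at most $\beta^2$, so the test is never triggered. Lemma~\ref{lem:progress} applies to each round, and $\Psi(M_0)\le n\ell$ by Lemma~\ref{lem:potential}. After $\lceil\ell^3\rceil$ rounds, $\E\Psi(M)$ is negligible. Hence $\Psi(M)\le1/4$ with probability $1-o(1)$.

The total variation distance between $\pi$ and $\pi^{Q_M}$ is at most $1-\rZ(Q_M)\le\Psi(M)$. By (K5) and Lemma~\ref{lem:potential},
\[
\Cov(\pi)\preceq64\Cov(\pi^{Q_M})\preceq64\sigma^2M\preceq M.\qquad\qed
\]

\end{document}
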